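\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\actson}{\curvearrowright}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}

\title{Stabilizers of Actions of Products of Groups and Their Lattices Without Property $(T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an ergodic probability-preserving action of a product of compactly generated locally compact groups, with stabilizers projecting densely to each factor, is essentially transitive unless a nonzero continuous homomorphism to $\R$ vanishes on the stabilizers. This settles the Stuck--Zimmer conjecture for irreducible actions of all higher-rank semisimple Lie groups. It also removes property $(T)$ from a theorem of Creutz: every ergodic nonatomic probability-preserving action of an irreducible lattice in a product of nondiscrete nonamenable simple Howe--Moore groups is essentially free. The proof is an elementary estimate for random walks on a single orbit.

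By a separate argument we prove character rigidity for all irreducible lattices in center-free higher-rank semisimple Lie groups, including cocompact lattices in products of rank-one groups.
\end{abstract}

\section{Introduction}

Margulis' normal subgroup theorem \cite{Ma91} holds for every irreducible lattice in a higher-rank semisimple group. Stuck and Zimmer \cite{SZ94} (see also \cite{NZ02}) extended it from normal subgroups to stabilizers of probability-preserving actions when the ambient Lie group has property $(T)$. They showed that, up to the center, irreducible actions of the group and ergodic actions of its irreducible lattices are essentially free or essentially transitive. The Stuck--Zimmer conjecture asserts that property $(T)$ is unnecessary.

Bader and Shalom \cite{BS06} carried the theory over to products of locally compact groups. Creutz and Peterson \cite{CP17}, Creutz \cite{Cr17}, and Hartman and Tamuz \cite{HT16} then obtained versions in which only some of the factors have property $(T)$. In particular, the main theorem of \cite{Cr17} gives essential freeness of ergodic nonatomic actions of an irreducible lattice in a center-free semisimple group having a connected factor with property $(T)$.

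Several results are now known when no factor has property $(T)$. Bader, Gelander and Levit \cite{BGL24} proved the conjecture under a stronger irreducibility hypothesis. Dogon, Glasner, Gorfine, Hanany and Levit \cite{DGGHL25} proved it for nonuniform lattices in characteristic other than $2$. Most recently, Machado and Yifrach \cite{MY26} proved it for all irreducible lattices in real semisimple groups, and for irreducible actions of real semisimple groups having a factor locally isomorphic to $\mathrm{SL}_2(\R)$. Their criterion requires a local spectral gap for the projected stabilizers. It leaves open the conjecture for groups such as $\mathrm{SL}_2(\mathbb{C}) \times \mathrm{SL}_2(\mathbb{C})$, and it does not address totally disconnected groups.

We prove a criterion that holds for arbitrary compactly generated factors and involves no spectral hypothesis.

\begin{theorem*}[Theorem \ref{T:main}]
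Let $G = G_1 \times \cdots \times G_k$, $k \geq 2$, be a product of compactly generated locally compact second countable groups. Let $(X,\nu)$ be an ergodic probability-preserving $G$-space such that almost every stabilizer projects densely to each $G_i$. Then exactly one of the following holds:
\begin{itemize}
\item $G \actson (X,\nu)$ is essentially transitive; or
\item for almost every $x$, some nonzero continuous homomorphism $G \to \R$ vanishes on $\stab(x)$.
\end{itemize}
\end{theorem*}

It follows that every irreducible action of a product of at least two compactly generated simple groups is essentially free or essentially transitive (Corollary \ref{C:simple}). For Lie groups this gives the full conjecture:

\begin{corollary*}[Corollary \ref{C:SZ}]
Let $G$ be a connected semisimple real Lie group with finite center, no compact factors and real rank at least two. A probability-preserving action of $G$ that is ergodic for each simple factor either is essentially transitive or has central stabilizers almost everywhere.
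\end{corollary*}

For lattices we obtain:

\begin{theorem*}[Theorem \ref{T:HMlattice}]
Let $\Gamma$ be an irreducible lattice in a product of at least two nondiscrete nonamenable simple locally compact second countable groups with the Howe--Moore property. Then every ergodic nonatomic probability-preserving action of $\Gamma$ is essentially free.
\end{theorem*}

This applies to products of simple algebraic groups over arbitrary local fields and to the Burger--Mozes lattices in products of trees \cite{BM00}. Compared with the statement for Howe--Moore groups in \cite{Cr17}, all hypotheses involving property $(T)$ are gone and the stabilizers are trivial rather than finite. We ask that the factors be nonamenable where \cite{Cr17} asks that they be noncompact, which makes no difference in these examples.

For lattices in Lie groups, stabilizer rigidity is a special case of character rigidity, which was conjectured by Connes. Character rigidity is known when some factor has property $(T)$ \cite{Be07,Pe14,BH21,BBHP22} and when the lattice is nonuniform \cite{PT16,DGGHL25}. We prove the remaining case, that of cocompact lattices in products of rank-one Lie groups.

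\begin{theorem*}[Theorem \ref{T:characters}]
Let $\Gamma$ be an irreducible lattice in a connected semisimple real Lie group with trivial center, no compact factors and real rank at least two. Then every character of $\Gamma$ is finite-dimensional or equal to $\delta_e$.
\end{theorem*}

\subsection{Cancellation Along Orbits}

The usual proofs first show that the action is amenable in some sense and then exclude the nontransitive amenable actions. We instead show directly that, for a suitable product probability measure $\mu$ on $G$,
\[
\sum_{n} \| \mu^{*(n+1)} * \delta_x - \mu^{*n} * \delta_x \| < \infty .
\]
The distribution of the random walk started at $x$ then converges in total variation to a probability measure on the orbit of $x$. By ergodicity that measure is $\nu$.

The starting point is that a signed measure carried along by the random walk can lose mass to cancellation only once. Since $\nu$ is invariant, the total cancellation seen from a typical point over all time is therefore finite. Section \ref{S:seminorms} makes this precise. The bookkeeping is in the spirit of the zero-two law of Ornstein and Sucheston \cite{OS70}.

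\subsection[Rescaling in Place of Property (T)]{Rescaling in Place of Property $(T)$}

If the series diverges, we rescale the partial sums of such series and pass to a limit. Elements of the stabilizer let us trade motion in one factor for motion in the others, a device that goes back to Margulis and is also central in \cite{BGL24,MY26}. The limit is then a seminorm in which no cancellation occurs at all, and such a seminorm yields a homomorphism to $\R$. Rescaled limits, and homomorphisms to $\R$ as the obstruction, appear in Shalom's work on reduced cohomology \cite{Sh00} and in \cite{BGL24}. Our limit is taken at one fixed point $x$, so the stabilizer cannot degenerate along the way.

\subsection{From Stabilizers to Characters}

A character has no orbits to walk on, and Section \ref{S:characters} uses a different argument. From Machado and Yifrach \cite{MY26} we take the idea of pushing an almost invariant vector to infinity in one factor, which preserves its almost invariance under the other factors, and then applying the Howe--Moore theorem. Their local spectral gap for stabilizers is not available here. We replace it by applying the spectral gap of $G/\Gamma$ to a field of trace class operators. This part relies on the charmenability theorem of Bader, Boutonnet, Houdayer and Peterson \cite{BBHP22}.

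\section{Preliminaries}

\subsection[G-Spaces and Stabilizers]{$G$-Spaces and Stabilizers}

All groups are locally compact and second countable, and \textbf{simple} means topologically simple. For a product $G = G_1 \times \cdots \times G_k$ we write $G_i' = \prod_{j \neq i} G_j$, and $\proj_i$ is the projection to $G_i$. We regard $G_i$ and $G_i'$ as subgroups of $G$.

\begin{definition}
A \textbf{$G$-space} $(X,\nu)$ is a standard Borel space with a Borel action of $G$ and an invariant probability measure. It is \textbf{essentially free} if $\stab(x) = \{ g : gx = x \}$ is trivial almost everywhere, and \textbf{essentially transitive} if some orbit is conull. When $G$ is a product, it is \textbf{irreducible} if each factor acts ergodically.
\end{definition}

Stabilizers in a $G$-space are closed and orbits are Borel (see \cite[Section 2.1]{Zi84}).

\subsection{Irreducible Lattices}

\begin{definition}
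A lattice $\Gamma < G_1 \times \cdots \times G_k$, $k \geq 2$, is \textbf{irreducible} if it projects densely to each $G_i'$.
\end{definition}

For products of noncompact simple groups this is the definition used in \cite{Cr17}.

\begin{proposition}\label{P:injective}
Let $\Gamma$ be an irreducible lattice in a product of nondiscrete nonabelian simple groups $G_1, \ldots, G_k$. Then each $\proj_i : \Gamma \to G_i$ is injective with dense image.
\end{proposition}
\begin{proof}
Density is clear. The kernel $N = \Gamma \cap G_i'$ is discrete and is normalized by a dense subgroup of $G_i'$, so it is normal in $G_i'$. For $j \neq i$, the group $N \cap G_j$ is discrete and normal in $G_j$, hence trivial. Since $[N,G_j] \subseteq N \cap G_j$, the group $N$ is central in $G_i'$, hence trivial.
\end{proof}

\subsection{The Howe--Moore Property}

\begin{definition}
A group $H$ has the \textbf{Howe--Moore property} if, in every unitary representation of $H$ without nonzero invariant vectors, all matrix coefficients vanish at infinity.
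\end{definition}

For such a group, a vector fixed by a closed noncompact subgroup is fixed by $H$.

By a \textbf{simple algebraic group} we mean the subgroup $\mathbf{H}(\mathbb{K})^+$ generated by the unipotent radicals of parabolic $\mathbb{K}$-subgroups, where $\mathbf{H}$ is a connected adjoint absolutely simple isotropic group over a local field $\mathbb{K}$. These include the connected noncompact center-free simple Lie groups. They are nondiscrete, nonamenable and simple \cite[Chapter I]{Ma91}, and they have the Howe--Moore property \cite{HM79}. So do the closed simple groups of automorphisms of a thick locally finite biregular tree that are $2$-transitive on the boundary \cite{BM00,Ci15}.

\begin{proposition}\label{P:HMcg}
A nonamenable group $H$ with the Howe--Moore property is compactly generated.
\end{proposition}
\begin{proof}
A proper open subgroup $U$ fixes a vector of $\ell^2(H/U)$ that $H$ does not fix, so $U$ is compact. If $H$ were not compactly generated, it would be a directed union of proper open subgroups, and hence amenable.
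\end{proof}

\subsection{Invariant Random Subgroups}

An \textbf{invariant random subgroup} of $H$ is a conjugation-invariant Borel probability measure on the Chabauty space of closed subgroups of $H$.

\begin{theorem}[Bader--Duchesne--L\'ecureux \cite{BDL16}]\label{T:BDL}
An invariant random subgroup of $H$ that is almost surely amenable is almost surely contained in the amenable radical of $H$.
\end{theorem}

\subsection{Characters and Spectral Gap}

This subsection is needed only in Section \ref{S:characters}.

\begin{definition}
A \textbf{character} of a countable group $\Gamma$ is an extreme point of the set of conjugation-invariant positive definite functions $\varphi$ with $\varphi(e) = 1$.
\end{definition}

Every character has the form $\varphi = \tau \circ \pi$, where $(M,\tau)$ is a finite factor and $\pi : \Gamma \to \mathcal{U}(M)$ is a homomorphism whose image generates $M$. The character is \textbf{finite-dimensional} if $M$ is.

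In the next two theorems $G$ is a product of at least two connected noncompact center-free simple Lie groups and $\Gamma < G$ is an irreducible lattice. By Margulis' theorem \cite{Ma91}, $\Gamma$ is arithmetic. It is of product type in the sense of \cite{BBHP22}, and its amenable radical is trivial.

\begin{theorem}[Bader--Boutonnet--Houdayer--Peterson {\cite[Theorem A]{BBHP22}}]\label{T:charm}
If $\varphi \neq \delta_e$ is a character of $\Gamma$, then the associated factor $M$ is amenable.
\end{theorem}

By Connes' theorem \cite{Co76}, $M$ is then finite-dimensional or is the hyperfinite $\mathrm{II}_1$ factor.

\begin{theorem}[Strong spectral gap]\label{T:gap}
No simple factor of $G$ has almost invariant vectors in $L^2_0(G/\Gamma)$.
\end{theorem}

This combines work of Burger--Sarnak, Clozel and Kleinbock--Margulis; see the introduction of \cite{KS09}. We use it in the following standard form: there are a compactly supported probability measure $\rho$ on $G_1'$ and a constant $C_0$ such that
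\begin{equation}\label{E:gap}
\Big\| f - \int f \Big\|^2 \leq C_0 \int \| f \circ s - f \|^2 \, d\rho(s) \qquad \text{for all } f \in L^2(G/\Gamma).
\end{equation}
Summing over an orthonormal basis extends \eqref{E:gap} to functions with values in a separable Hilbert space.

\section{Orbit Seminorms}\label{S:seminorms}

In this section and the next, $G = G_1 \times \cdots \times G_k$ is a product of $k \geq 2$ compactly generated groups and $(X,\nu)$ is a $G$-space.

\subsection{Definition and Basic Properties}

Fix a symmetric, open, relatively compact, generating neighborhood $V_i$ of the identity in $G_i$. Fix a probability measure $\mu_i$ on $G_i$ whose density with respect to Haar measure is continuous, compactly supported and positive on $V_i$.

Measures on $G$ will be finite, real and compactly supported. We write convolution as a product, and we write $g$ for the point mass at $g \in G$. For a measure $a$ on $G$, the measure $a\delta_x$ on $X$ is the image of $a$ under $g \mapsto gx$. The total variation norm is $\| \cdot \|$. Measures on different factors commute. Set
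\[
\mu = \mu_1 \cdots \mu_k, \qquad \mu_i' = \prod_{j \neq i} \mu_j, \qquad S = \operatorname{supp} \mu .
\]
Since $\mu$ is absolutely continuous, $g \mapsto \mu g$ is norm continuous.

\begin{definition}
For $x \in X$ and $N \geq 1$, the \textbf{orbit seminorm} of a measure $a$ on $G$ is
\[
q_N^x(a) = \sum_{n=1}^{N} \| \mu^n a \delta_x \| .
\]
For a nonempty norm-bounded set $A$ of measures, put $q_N^x(A) = \sup_{a \in A} q_N^x(a)$. For nonempty $Q \subseteq G$, put $D(Q) = \{ g - h : g,h \in Q \}$ and $\diam_N^x(Q) = q_N^x(D(Q))$.
\end{definition}

The function $x \mapsto q_N^x(a)$ is Borel, since total variation can be computed on a countable generating algebra. We have $q_N^x(a) \leq N \| \mu a \|$ and $L^1(G)$ is separable, so the supremum defining $q_N^x(A)$ may be taken over a countable subset independent of $x$. Thus $x \mapsto q_N^x(A)$ is bounded and Borel.

\begin{proposition}\label{P:basic}
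Let $a$ be a measure on $G$.
\begin{enumerate}
\item[(i)] If $m$ is a positive measure, then $q_N^x(am) \leq \int q_N^{gx}(a) \, dm(g)$.
\item[(ii)] If $a(G) = 0$ and $a$ is supported in $Q$, then $q_N^x(a) \leq \|a\| \diam_N^x(Q)$.
\item[(iii)] If $\rho$ is $\mu$ or one of the $\mu_i'$, then $q_N^x(a) - \|a\| \leq q_N^x(\rho a) \leq q_N^x(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), use $\mu^n a m \delta_x = \int \mu^n a \delta_{gx} \, dm(g)$. For (ii), fix $h \in Q$ and use $a = \int (g-h) \, da(g)$. For (iii), note that $\rho$ commutes with $\mu$ and that $\mu = \rho'\rho$ for a probability measure $\rho'$. Hence
\[
\| \mu^{n+1} a \delta_x \| \leq \| \mu^n \rho a \delta_x \| \leq \| \mu^n a \delta_x \| .
\]
Now sum over $1 \leq n \leq N$.
\end{proof}

\subsection{The Cancellation Estimate}

The error in Proposition \ref{P:basic}(iii) does not depend on $N$. Together with the invariance of $\nu$, this shows that averaging over $G_i'$ barely changes the seminorm of a measure on $G_i$.

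\begin{theorem}\label{T:cancel}
Let $A$ be a nonempty norm-bounded set of measures on $G_i$, and let $Q \subseteq G_i'$ be compact. There are Borel functions $E_N : X \to [0,\infty)$ with $\sup_N \int E_N \, d\nu < \infty$ such that
\[
| q_N^x(Am) - q_N^x(A) | \leq E_N(x) \big( 1 + q_N^x(A) \big)^{3/4}
\]
for all $N$, all $x \in X$ and all probability measures $m$ on $Q$.
\end{theorem}
\begin{proof}
Let $c = \sup_{a \in A} \|a\|$. The measures $\widetilde{m} = \mu_i' m$ on $G_i'$ have uniformly bounded densities supported in one compact set. For large $r$, the density of $\rho = (\mu_i')^r$ is continuous and positive on that set. Fix such an $r$. There is then a constant $K$, independent of $m$, with $\widetilde{m} \leq K\rho$.

Fix $N$, put $u(x) = q_N^x(A)$, and write $Pf(x) = \int f(gx) \, d\rho(g)$. The elements of $A$ commute with $\mu_i'$, so Proposition \ref{P:basic} gives
\begin{equation}\label{E:first}
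| q_N^x(Am) - q_N^x(A\widetilde{m}) | \leq c \qquad \text{and} \qquad u(x) - rc \leq q_N^x(A\rho) \leq Pu(x).
\end{equation}
Therefore $J = Pu - u + rc$ is nonnegative. Since $u$ is bounded and $\nu$ is invariant, $\int J \, d\nu = rc$.

Write $\rho = K^{-1}\widetilde{m} + m_0$ with $m_0 \geq 0$. Then
\begin{align*}
u(x) - rc \leq q_N^x(A\rho) &\leq K^{-1} q_N^x(A\widetilde{m}) + \int u(gx) \, dm_0(g) \\
&= Pu(x) - K^{-1} \Big( \int u(gx) \, d\widetilde{m}(g) - q_N^x(A\widetilde{m}) \Big).
\end{align*}
Together with Proposition \ref{P:basic}(i), this gives
\begin{equation}\label{E:second}
0 \leq \int u(gx) \, d\widetilde{m}(g) - q_N^x(A\widetilde{m}) \leq K J(x).
\end{equation}

It remains to compare $u(gx)$ with $u(x)$. Put $v = \sqrt{1+u} \geq 1$ and
\[
B(x) = \frac{1}{v(x)} \int \big( v(gx) - v(x) \big)^2 \, d\rho(g).
\]
Expanding the square gives $B = (Pu - u)/v + 2(v - Pv) \leq J + 2(v - Pv)$. Hence $\int B \, d\nu \leq rc$. With $t = v(gx) - v(x)$ we have $|u(gx) - u(x)| \leq t^2 + 2v(x)|t|$. By the Cauchy--Schwarz inequality,
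\[
\int |u(gx) - u(x)| \, d\rho(g) \leq v(x)B(x) + 2v(x)\sqrt{v(x)B(x)} \leq v(x)^{3/2} \big( 1 + 2B(x) \big).
\]
Since $\widetilde{m} \leq K\rho$, it follows that
\begin{equation}\label{E:third}
\Big| \int u(gx) \, d\widetilde{m}(g) - u(x) \Big| \leq K \big( 1 + 2B(x) \big) \big( 1 + u(x) \big)^{3/4}.
\end{equation}
By \eqref{E:first}, \eqref{E:second} and \eqref{E:third} we may take $E_N = c + K(1 + J + 2B)$. This function does not depend on $m$, and its integral is at most $c + K(1 + 3rc)$.
\end{proof}

\subsection{Regular Points}

Fix a countable dense subgroup $\Sigma_i < G_i$. Let $\mathcal{A}_i$ be the countable family consisting of
\begin{itemize}
\item the singletons $\{a\}$ with $a \in \Z[\Sigma_i]$;
\item the sets $D(V_i s)$ with $s \in \Sigma_i$; and
\item the sets $D(V_i^n)$ with $n \geq 1$.
\end{itemize}

\begin{definition}
A point $x \in X$ is \textbf{regular} if there is an infinite set $\mathcal{N} \subseteq \mathbb{N}$ with the following property. For every $i$, every $A \in \mathcal{A}_i$ and every compact $Q \subseteq G_i'$ there is a constant $C$ such that
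\begin{equation}\label{E:regular}
| q_N^x(Am) - q_N^x(A) | \leq C \big( 1 + q_N^x(A) \big)^{3/4}
\end{equation}
for all $N \in \mathcal{N}$ and all probability measures $m$ on $Q$.
\end{definition}

\begin{proposition}\label{P:regular}
Almost every point is regular. If $x$ is regular, $A \in \mathcal{A}_i$, and $m$ is a finitely supported probability measure on $\proj_i \stab(x)$, then \eqref{E:regular} also holds for this $m$, for some $C$ and all $N \in \mathcal{N}$.
\end{proposition}
\begin{proof}
Taking $Q$ from an exhausting sequence, there are only countably many triples $(i,A,Q)$ to consider. Enumerate them, and let $E_N^{(j)}$ be the functions given by Theorem \ref{T:cancel} for the $j$-th triple. Choose $w_j > 0$ such that $F_N = \sum_j w_j E_N^{(j)}$ has integral at most $1$ for every $N$. By Fatou's lemma, for almost every $x$ the sequence $F_N(x)$ is bounded along some infinite set $\mathcal{N}$. Each $E_N^{(j)}(x)$ is then bounded along $\mathcal{N}$, so $x$ is regular.

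If $\ell \in \proj_i \stab(x)$, there is $\ell' \in G_i'$ with $\ell x = \ell' x$. So for $m$ as in the statement there is a finitely supported probability measure $m'$ on $G_i'$ with $m\delta_x = m'\delta_x$. Then $q_N^x(Am) = q_N^x(Am')$, which proves the second assertion.
\end{proof}

\section{The Summability Theorem for Products}

\begin{theorem}\label{T:sum}
Let $x$ be a regular point such that $\proj_i \stab(x)$ is dense in $G_i$ for every $i$. If no nonzero continuous homomorphism $G \to \R$ vanishes on $\stab(x)$, then
\begin{equation}\label{E:sum}
\sum_{n=1}^{\infty} \| \mu^{n+1}\delta_x - \mu^n \delta_x \| < \infty .
\end{equation}
\end{theorem}

Throughout this section we fix a regular point $x$ for which every $L_i = \proj_i \stab(x)$ is dense, and we drop $x$ from the notation. The index $N$ ranges over $\mathcal{N}$, and implied constants do not depend on $N$. Put
\[
R_N = \max_i \diam_N(V_i^2).
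\]
This sequence is nondecreasing.

\subsection{Bounds on Compact Sets}

\begin{proposition}\label{P:compact}
Let $Q \subseteq G$ be compact and nonempty. Then $\diam_N(Q) = O(1 + R_N)$, and there is a constant $C_Q$ such that
\begin{equation}\label{E:equi}
q_N(g-h) \leq 2 + C_Q (1 + R_N) \| \mu g - \mu h \| \qquad \text{for all } g,h \in Q.
\end{equation}
\end{proposition}
\begin{proof}
Let $s \in \Sigma_i$ and put $t_N = \diam_N(V_i s)$. Choose $\ell \in L_i$ with $s\ell \in V_i$. Then $D(V_i s)\ell \subseteq D(V_i^2)$, so Proposition \ref{P:regular} gives $t_N \leq R_N + C(1+t_N)^{3/4}$. Hence
\begin{equation}\label{E:translate}
\diam_N(V_i s) = O(1 + R_N) \qquad \text{for each } s \in \Sigma_i.
\end{equation}

The subgroup generated by $\Sigma_i \cap V_i$ is dense in $G_i$. It therefore meets $V_i s$ for each $s \in \Sigma_i$, and so it equals $\Sigma_i$. Thus each $s \in \Sigma_i$ is the end of a chain $e = s_0, s_1, \ldots, s_n = s$ in $\Sigma_i$ with $s_{j+1} \in V_i s_j$. By \eqref{E:translate} and the triangle inequality, $q_N(s - e) = O(1+R_N)$. A relatively compact subset of $G_i$ is covered by finitely many of the sets $V_i s$. Consequently $\diam_N(V_i^n) = O(1+R_N)$ for every $n$.

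Now choose $n$ with $Q \subseteq V_1^n \times \cdots \times V_k^n$. For $g = g_1 \cdots g_k \in Q$ we have
\[
g - e = \sum_{i=1}^k (g_i - e) \, g_1 \cdots g_{i-1}.
\]
Here $g_i - e \in D(V_i^n)$, and $g_1 \cdots g_{i-1}$ lies in a fixed compact subset of $G_i'$. By \eqref{E:regular}, $q_N(g - e) = O(1+R_N)$ uniformly in $g \in Q$. This proves the first assertion.

By Proposition \ref{P:basic}(iii) and (ii),
\[
q_N(g-h) \leq 2 + q_N(\mu g - \mu h) \leq 2 + \| \mu g - \mu h \| \diam_N(SQ).
\]
The first assertion, applied to $SQ$, now gives \eqref{E:equi}.
\end{proof}

\subsection{The Limit Seminorm}

Let $I \subseteq \R[G]$ be the space of finitely supported measures of total mass zero.

\begin{proposition}\label{P:limit}
If $R_N \to \infty$, then there is a nonzero seminorm $p$ on $I$ such that
\begin{enumerate}
\item[(i)] $p(g - h) \to 0$ as $g \to h$, for every $h \in G$;
\item[(ii)] $p(y\lambda - y) = 0$ for all $y \in G$ and $\lambda \in \stab(x)$; and
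\item[(iii)] $p\big( (g-e)(h-e)y \big) = 0$ for all $i$, all $g,h \in G_i$ and all $y \in G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $p(a) = \lim q_N(a)/R_N$, the limit being taken along a free ultrafilter on $\mathcal{N}$. By Proposition \ref{P:compact} this is a finite seminorm on $I$, and $p(g-h) \leq C_Q \| \mu g - \mu h \|$ for $g,h$ in a compact set $Q$. This gives (i). Statement (ii) holds because $(y\lambda - y)\delta_x = 0$.

To see that $p \neq 0$, let $Q$ be a compact set containing every $V_i^2$, and let $\varepsilon > 0$. There is a finite set $F \subseteq Q$ such that each $g \in Q$ satisfies $\| \mu g - \mu h \| < \varepsilon$ for some $h \in F$. By \eqref{E:equi},
\[
R_N \leq \diam_N(F) + 4 + 2\varepsilon C_Q (1 + R_N).
\]
Hence $\max_{g,h \in F} p(g-h) \geq 1 - 2\varepsilon C_Q$, which is positive for small $\varepsilon$.

We turn to (iii). Let $a \in I \cap \Z[\Sigma_i]$, and let $m$ be a finitely supported probability measure on $G_i'$ or on $L_i$. Since $q_N(a) = O(1+R_N)$, estimate \eqref{E:regular} and Proposition \ref{P:regular} give $|q_N(am) - q_N(a)| = O((1+R_N)^{3/4})$. Thus
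\begin{equation}\label{E:nocancel}
p(am) = p(a).
\end{equation}
By (i), for fixed coefficients $t_j$ with sum zero, $p(\sum t_j g_j)$ depends continuously on the points $g_j$. The groups $\Sigma_i$ and $L_i$ are dense in $G_i$. Therefore \eqref{E:nocancel} holds for every $a \in I \cap \Z[G_i]$ and every finitely supported probability measure $m$ on $G_i'$ or on $G_i$. Applying it to two point masses in turn shows that $p(ay) = p(a)$ for such $a$ and all $y \in G$.

Now let $g,h \in G_i$. Apply \eqref{E:nocancel} with $a = (g-e)(h-e)$ and $m = \frac1n (e + h + \cdots + h^{n-1})$. We get
\[
p(ay) = p(a) = \frac1n \, p\big( (g-e)h^n - (g-e) \big) \leq \frac2n \, p(g-e).
\]
Letting $n \to \infty$ proves (iii).
\end{proof}

\subsection{Constructing the Homomorphism}

\begin{proof}[Proof of Theorem \ref{T:sum}]
The $N$-th partial sum in \eqref{E:sum} is $q_N(\mu - e) \leq 2\diam_N(S) = O(1+R_N)$. So it suffices to show that $R_N$ is bounded.

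Suppose it is not, and let $p$ be given by Proposition \ref{P:limit}. By the Hahn--Banach theorem there is a nonzero linear functional $\psi$ on $I$ with $|\psi| \leq p$. The function $f(y) = \psi(y - e)$ on $G$ is nonconstant and continuous, and it is invariant under right translation by $\stab(x)$.

For a function $F$ on $G$, put $(\partial_g F)(y) = F(gy) - F(y)$. These operators preserve continuity and right $\stab(x)$-invariance. For $g,h$ in the same factor,
\[
(\partial_h \partial_g f)(y) = \psi\big( (g-e)(h-e)y \big) = 0.
\]
For $g,h$ in different factors, $\partial_g$ and $\partial_h$ commute. Consider a product of more than $k$ operators $\partial_g$ with $g \in \bigcup_i G_i$. Some factor occurs at least twice, and we may move all the operators from that factor to the right. Hence the product annihilates $f$.

There is therefore a largest $n \geq 0$ for which some product of $n$ such operators sends $f$ to a nonconstant function $F$. Then $\partial_g F$ is constant for each $g \in \bigcup_i G_i$. Since $(\partial_{gh}F)(y) = (\partial_g F)(hy) + (\partial_h F)(y)$, the function $\partial_g F$ is a constant $\chi(g)$ for every $g \in G$, and $\chi$ is a homomorphism. As $\chi = F - F(e)$, it is continuous and nonzero, and it vanishes on $\stab(x)$. This contradicts the hypothesis.
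\end{proof}

\section{Actions of Products of Groups}

\subsection{Stabilizers with Dense Projections}

\begin{theorem}\label{T:main}
Let $G = G_1 \times \cdots \times G_k$, $k \geq 2$, be a product of compactly generated groups. Let $(X,\nu)$ be an ergodic $G$-space such that $\proj_i \stab(x)$ is dense in $G_i$ for every $i$ and almost every $x$. Then exactly one of the following holds:
\begin{itemize}
\item $G \actson (X,\nu)$ is essentially transitive; or
\item for almost every $x$, some nonzero continuous homomorphism $G \to \R$ vanishes on $\stab(x)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $X_0$ be the Borel set of points satisfying \eqref{E:sum}. If $\nu(X_0) = 0$, then the second alternative holds by Proposition \ref{P:regular} and Theorem \ref{T:sum}.

Suppose $\nu(X_0) > 0$. For $x \in X_0$, the measures $\mu^n \delta_x$ converge in norm to a probability measure $\eta_x$ with $\eta_x(Gx) = 1$. Consider the contraction $Pf(x) = \int f(gx) \, d\mu(g)$ of $L^2(X,\nu)$. By strict convexity, a $P$-fixed vector is fixed by $S$, hence by $G$, and so it is constant. For a Borel set $E$, the mean ergodic theorem therefore shows that the Ces\`aro averages of $P^n 1_E(x) = (\mu^n\delta_x)(E)$ converge in $L^2$ to $\nu(E)$. Thus $\eta_x(E) = \nu(E)$ for almost every $x \in X_0$. Letting $E$ range over a countable generating algebra, we find $x \in X_0$ with $\eta_x = \nu$. Then $\nu(Gx) = 1$.

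Finally, suppose that $\nu(Gx) = 1$ and that a continuous homomorphism $\chi : G \to \R$ vanishes on $\stab(x)$. The map $gx \mapsto \chi(g)$ sends $\nu$ to a probability measure on $\R$ that is invariant under translation by $\chi(G)$. Hence $\chi = 0$, and the alternatives exclude each other.
\end{proof}

\begin{remark}
Let an abelian group $H$ act freely, ergodically and not essentially transitively on $(X,\nu)$, and let $H \times H$ act through $(s,t) \mapsto s+t$. The stabilizers project onto both factors. The case $H = \R$ shows that the second alternative occurs. The case $H = \bigoplus_{\mathbb{N}} \Z/2\Z$ shows that compact generation cannot be omitted.
\end{remark}

\subsection{Irreducible Actions}

\begin{corollary}\label{C:simple}
Let $G$ be a product of at least two compactly generated simple groups. Then every irreducible $G$-space is essentially free or essentially transitive.
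\end{corollary}
\begin{proof}
We first recall the standard reduction used in \cite{BS06,Cr17,HT16}. For open $U \subseteq G_i$, the set of $x$ such that $\proj_i \stab(x)$ meets $U$ is analytic and $G_i'$-invariant, so it is null or conull. Using a countable base, we see that $\overline{\proj_i \stab(x)}$ equals a fixed closed subgroup $N_i$ almost everywhere. By equivariance $N_i$ is normal, so it is trivial or equal to $G_i$.

Let $T = \{ i : N_i = G_i \}$ and $G_T = \prod_{i \in T} G_i$. Almost every stabilizer lies in $G_T$. If $T$ is empty, the action is essentially free. If $T = \{i\}$, then $\stab(x) = G_i$ almost everywhere, and $\nu$ is a point mass because $G_i$ is ergodic. If $|T| \geq 2$, then Theorem \ref{T:main} applies to the ergodic action of $G_T$. A simple group has no nonzero continuous homomorphism to $\R$, so $G_T$ has a conull orbit.
\end{proof}

\begin{corollary}\label{C:SZ}
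Let $G$ be a connected semisimple real Lie group with finite center $Z$, no compact factors and real rank at least two. Let $(X,\nu)$ be a $G$-space on which each simple factor acts ergodically. Then either the action is essentially transitive or $\stab(x) \subseteq Z$ almost everywhere.
\end{corollary}
\begin{proof}
Since $Z$ is finite, $X/Z$ is a $G/Z$-space, and each simple factor acts ergodically on it. This action is essentially free or essentially transitive: by the Stuck--Zimmer theorem \cite{SZ94,NZ02} if $G/Z$ is simple, and by Corollary \ref{C:simple} otherwise. In the free case $\stab(x) \subseteq Z$ almost everywhere. In the transitive case, the preimage in $X$ of the conull orbit is a single $G$-orbit.
\end{proof}

\section{Actions of Lattices in Product Groups}

\subsection{Lattices in Products of Compactly Generated Groups}

\begin{theorem}\label{T:lattice}
Let $\Gamma$ be a lattice in a product $G$ of at least two compactly generated groups, and let $(X,\nu)$ be an ergodic $\Gamma$-space. Assume that, for almost every $x$, the group $\stab_\Gamma(x)$ projects densely to each factor and is not annihilated by any nonzero continuous homomorphism $G \to \R$. Then $\nu$ is carried by a finite orbit.
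\end{theorem}
\begin{proof}
The induced space $G \times_\Gamma X$ is an ergodic $G$-space. The stabilizer of the point $[g,x]$ is $g \stab_\Gamma(x) g^{-1}$, and the orbit of this point has measure $\nu(\Gamma x)$. By Theorem \ref{T:main}, $\nu(\Gamma x) = 1$ for some $x$. A countable orbit carrying an invariant probability measure is finite.
\end{proof}

The lattice in this theorem is not assumed to be cocompact, integrable or finitely generated.

\subsection{Lattices in Products of Howe--Moore Groups}

The first case in the next proof is the argument with projected actions from \cite[Section 8]{Cr17}. Theorem \ref{T:BDL} handles the bounded elements which that argument leaves untreated.

\begin{proposition}\label{P:dense}
Let $H$ be a nonamenable simple group with the Howe--Moore property, and let $\Lambda < H$ be a countable dense subgroup, regarded as a discrete group. If $(X,\nu)$ is an ergodic $\Lambda$-space that is not essentially free, then $\stab_\Lambda(x)$ is dense in $H$ almost everywhere.
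\end{proposition}
\begin{proof}
Let $\theta$ be the distribution of $\overline{\stab_\Lambda(x)}$. It is invariant and ergodic under $\Lambda$. Since conjugation is continuous, it is an ergodic invariant random subgroup of $H$. Call a finitely generated subgroup $F < \Lambda$ \emph{essential} if it is contained in $\stab_\Lambda(x)$ for a positive measure set of $x$. By countability, for almost every $x$ all finitely generated subgroups of $\stab_\Lambda(x)$ are essential.

Suppose some essential $F$ has noncompact closure. The set of closed subgroups containing $F$ is closed and $\overline{F}$-invariant, and it has positive $\theta$-measure. By the Howe--Moore property and ergodicity it is conull, so it contains the support of $\theta$. The intersection of the groups in that support is then a closed normal subgroup containing $F$. It must be $H$, and so $\theta = \delta_H$.

Otherwise, almost every $\overline{\stab_\Lambda(x)}$ is the closure of an increasing union of compact subgroups, and is therefore amenable. The amenable radical of $H$ is trivial. By Theorem \ref{T:BDL} the action is essentially free, contrary to assumption.
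\end{proof}

\begin{theorem}\label{T:HMlattice}
Let $G$ be a product of at least two nondiscrete nonamenable simple groups with the Howe--Moore property, and let $\Gamma < G$ be an irreducible lattice. Then every ergodic $\Gamma$-space is essentially free or is carried by a finite orbit. In particular, every ergodic nonatomic $\Gamma$-space is essentially free.
\end{theorem}
\begin{proof}
Assume the action is not essentially free. By Proposition \ref{P:injective}, $\Gamma$ embeds densely in each factor. By Proposition \ref{P:dense}, almost every stabilizer projects densely to each factor. The factors are compactly generated by Proposition \ref{P:HMcg}, and they have no nonzero continuous homomorphisms to $\R$. Now apply Theorem \ref{T:lattice}.
\end{proof}

\begin{corollary}\label{C:algebraic}
Let $\Gamma$ be an irreducible lattice in a product of at least two simple algebraic groups over local fields of any characteristic. Then every ergodic nonatomic $\Gamma$-space is essentially free.
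\end{corollary}
\begin{proof}
Simple algebraic groups satisfy the hypotheses of Theorem \ref{T:HMlattice}.
\end{proof}

\section{Characters of Lattices in Semisimple Groups}\label{S:characters}

Until the final theorem, $G$ is a product of at least two connected noncompact center-free simple Lie groups and $\Gamma < G$ is an irreducible lattice. Write $G = G_1 \times G'$ with $G' = G_1'$, and let $\gamma'$ denote the $G'$-coordinate of $\gamma$. Let $\zeta$ be the invariant probability measure on $G/\Gamma$.

Suppose that $\pi : \Gamma \to \mathcal{U}(M)$ generates the hyperfinite $\mathrm{II}_1$ factor $(M,\tau)$, and put $\varphi = \tau \circ \pi$. We will show that $\varphi$ vanishes away from the identity.

\subsection{The Induced Representation}

Let $\mathcal{H}$ be the space of Hilbert--Schmidt operators on $L^2(M)$, with the representation $\sigma(\gamma)\xi = \pi(\gamma)\xi\pi(\gamma)^*$. Call a measurable map $\Phi : G \to \mathcal{H}$ \textbf{equivariant} if $\Phi(g\gamma) = \sigma(\gamma)^{-1}\Phi(g)$ for all $g \in G$ and $\gamma \in \Gamma$. Let $\mathcal{K}$ be the Hilbert space of equivariant maps that are square integrable over $G/\Gamma$. The group $G$ acts on $\mathcal{K}$ by $(h\Phi)(g) = \Phi(h^{-1}g)$.

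\begin{proposition}\label{P:noinv}
The space $\mathcal{K}$ has no nonzero $G_1$-invariant vectors.
\end{proposition}
\begin{proof}
Such a vector gives a nonzero measurable map $\Psi : G' \to \mathcal{H}$ with $\Psi(s\gamma') = \sigma(\gamma)^{-1}\Psi(s)$ almost everywhere. Since $\Gamma$ projects densely to $G'$, the norm of $\Psi$ is essentially constant. After convolving on the left with a suitable function in $C_c(G')$, we may assume that $\Psi$ is continuous. Then $\Psi(e)$ is a nonzero element of
\[
\mathcal{H}_c = \{ \xi \in \mathcal{H} : \sigma(\gamma_n)\xi \to \xi \text{ whenever } \gamma_n' \to e \}.
\]

This closed subspace is invariant under $\sigma(\Gamma)$ and under its commutant. So the projection $c$ onto $\mathcal{H}_c$ is a central element of $\sigma(\Gamma)''$. If $\gamma_n' \to s$ and $\xi \in \mathcal{H}_c$, then $\sigma(\gamma_n)\xi$ is a Cauchy sequence. Taking limits defines a continuous unitary representation $\widetilde{\sigma}$ of $G'$ on $\mathcal{H}_c$, with values in $c\,\sigma(\Gamma)''$, such that $\widetilde{\sigma}(\gamma') = c\,\sigma(\gamma)$.

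As $\sigma = \pi \otimes \overline{\pi}$, the algebra $\sigma(\Gamma)''$ lies in $M \mathbin{\overline{\otimes}} \overline{M}$ and has a faithful normal trace $\widetilde{\tau}$. The function $\widetilde{\tau} \circ \widetilde{\sigma}$ on $G'$ is continuous and conjugation-invariant. The conjugacy class of a unipotent element $u$ has $e$ in its closure. Hence $\widetilde{\tau}(\widetilde{\sigma}(u)) = \widetilde{\tau}(c)$, and faithfulness gives $\widetilde{\sigma}(u) = c$. Unipotent elements generate $G'$, so $\widetilde{\sigma}$ is trivial.

Thus $\Psi(e)$ is a nonzero compact operator commuting with $M$. This gives a nonzero finite-dimensional $M$-invariant subspace of $L^2(M)$, which is impossible for a $\mathrm{II}_1$ factor.
\end{proof}

\begin{definition}
Let $Q \subseteq G'$ and $\varepsilon > 0$. An equivariant Borel map $\Phi$ from $G$ to the unit sphere of $\mathcal{H}$ is \textbf{$(Q,\varepsilon)$-admissible} if
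\begin{enumerate}
\item[(a)] $\langle \Phi(g), \Phi(g\gamma) \rangle \geq |\varphi(\gamma)|^2$ for all $g \in G$ and $\gamma \in \Gamma$; and
\item[(b)] there is a Borel function $\omega$ on $G/\Gamma$ with $\| \omega \|_{L^2} \leq \varepsilon$ such that $\| \Phi(sg) - \Phi(g) \| \leq \omega(g\Gamma)$ for all $s \in Q$ and $g \in G$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P:admissible}
For every nonempty open relatively compact $Q \subseteq G'$ and every $\varepsilon > 0$ there is a $(Q,\varepsilon)$-admissible map $\Phi$. Moreover, $t\Phi$ is then $(Q,\varepsilon)$-admissible for every $t \in G_1$.
\end{proposition}
\begin{proof}
Let $M_n$ be an increasing sequence of finite-dimensional subfactors generating $M$, with trace-preserving conditional expectations $\mathbb{E}_n$. Let $p_n$ be the projection of $L^2(M)$ onto $L^2(M_n)$, and put $\xi_n = p_n / \sqrt{\Tr p_n}$. For $u = \pi(\gamma)$ we have $p_n u p_n = \mathbb{E}_n(u)p_n$. By uniqueness of the trace on $M_n$,
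\[
\langle \sigma(\gamma)\xi_n, \xi_n \rangle = \frac{\Tr(u p_n u^* p_n)}{\Tr p_n} = \tau\big( \mathbb{E}_n(u)\mathbb{E}_n(u)^* \big).
\]
This number is at least $|\tau(u)|^2 = |\varphi(\gamma)|^2$, and it tends to $1$ as $n \to \infty$.

Choose a Borel section of $G \to G/\Gamma$ that maps compact sets to relatively compact sets, and let $F$ be its image. Then $G = \bigsqcup_{\delta \in \Gamma} F\delta$, and each compact set meets only finitely many of these translates. Define $\Phi_n(f\delta) = \sigma(\delta)^{-1}\xi_n$ for $f \in F$ and $\delta \in \Gamma$. For $g = f\delta$,
\[
\langle \Phi_n(g), \Phi_n(g\gamma) \rangle = \langle \sigma(\delta\gamma\delta^{-1})\xi_n, \xi_n \rangle \geq |\varphi(\delta\gamma\delta^{-1})|^2 = |\varphi(\gamma)|^2 ,
\]
which is (a). The pointwise bound in (b) holds with
\[
\omega_n(f\Gamma) = \max \{ \| \sigma(\delta)\xi_n - \xi_n \| : Qf \cap F\delta \neq \emptyset \}, \qquad f \in F.
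\]
The maximum is over a finite set, so $\omega_n \to 0$ pointwise. Since $\omega_n \leq 2$, the map $\Phi_n$ is $(Q,\varepsilon)$-admissible for large $n$.

For the last assertion, replace $\omega$ by $z \mapsto \omega(t^{-1}z)$ and use that $t$ commutes with $Q$.
\end{proof}

\subsection{Matrix Coefficients Along a Conjugacy Class}

Fix $\gamma \in \Gamma \setminus \{e\}$. Fix a relatively compact open set $B \subseteq G$ that injects into $G/\Gamma$, and let $\beta > 0$ be its measure for the Haar measure corresponding to $\zeta$. For $g \in B$ write
\[
g\gamma g^{-1} = \ell_g s_g, \qquad \ell_g \in G_1, \quad s_g \in G'.
\]
By Proposition \ref{P:injective}, $\ell_g \neq e$. Choose an open relatively compact set $Q \subseteq G'$ containing every $s_g^{-1}$ and the support of the measure $\rho$ in \eqref{E:gap}. Choose a compact set $U \subseteq G_1$ of Haar measure $1$, and a compact set $\Omega \subseteq G_1$ containing $U$ and every $U\ell_g$. We write $|\Omega|$ for the Haar measure of $\Omega$.

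\begin{proposition}\label{P:class}
Every $(Q,\varepsilon)$-admissible map $\Phi$ satisfies
\[
\operatorname{Re} \int_B \int_U \langle h\ell_g h^{-1}\Phi, \Phi \rangle_{\mathcal{K}} \, dh \, dg \ \geq\ \beta |\varphi(\gamma)|^2 - \varepsilon - 4|\Omega|\sqrt{2C_0\varepsilon}.
\]
\end{proposition}
\begin{proof}
Write $\| \cdot \|_1$ and $\| \cdot \|_2$ for the trace and Hilbert--Schmidt norms. For $y \in G$ define
\[
W_y : L^2(\Omega) \to \mathcal{H}, \qquad W_y f = \int_\Omega f(h)\Phi(hy) \, dh .
\]
Then $\| W_y \|_2^2 = |\Omega|$. By equivariance, the positive trace class operator $T_z = W_y^* W_y$ on $L^2(\Omega)$ depends only on $z = y\Gamma$.

We first show that $T_z$ is nearly constant. Let $s \in Q$. Since $s$ commutes with $\Omega$, we have $\| W_{sy} - W_y \|_2^2 \leq \int_\Omega \omega(hz)^2 \, dh$. Also $\| T_{sz} - T_z \|_1 \leq 2|\Omega|^{1/2} \| W_{sy} - W_y \|_2$. The Powers--St{\o}rmer inequality \cite{PS70} states that $\| A^{1/2} - A'^{1/2} \|_2^2 \leq \| A - A' \|_1$ for positive trace class operators. Hence
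\[
\int \| T_{sz}^{1/2} - T_z^{1/2} \|_2^2 \, d\zeta(z) \leq \int \| T_{sz} - T_z \|_1 \, d\zeta(z) \leq 2|\Omega|\varepsilon .
\]
Put $R = \int T_z^{1/2} \, d\zeta(z)$. Applying \eqref{E:gap} to the function $z \mapsto T_z^{1/2}$ gives $\int \| T_z^{1/2} - R \|_2^2 \, d\zeta \leq 2C_0|\Omega|\varepsilon$. Since $\| R \|_2 \leq |\Omega|^{1/2}$, we have $\| T_z - R^2 \|_1 \leq 2|\Omega|^{1/2} \| T_z^{1/2} - R \|_2$. With $\overline{T} = \int T_z \, d\zeta(z)$, it follows that
\begin{equation}\label{E:nearconstant}
\int \| T_z - \overline{T} \|_1 \, d\zeta(z) \leq 2 \int \| T_z - R^2 \|_1 \, d\zeta(z) \leq 4|\Omega|\sqrt{2C_0\varepsilon}.
\end{equation}

For $\ell \in G_1$ with $U\ell \subseteq \Omega$, define $J_\ell : L^2(U) \to L^2(\Omega)$ by $(J_\ell f)(h) = f(h\ell^{-1})$, extended by zero. This is an isometry because $G_1$ is unimodular. We have $W_y J_\ell f = \int_U f(h)\Phi(h\ell y) \, dh$, and so
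\begin{equation}\label{E:local}
\Tr( J_\ell^* T_{y\Gamma} J_e ) = \int_U \langle \Phi(hy), \Phi(h\ell y) \rangle \, dh .
\end{equation}
Integrating over $y\Gamma$ with $\ell$ fixed gives
\begin{equation}\label{E:global}
\Tr( J_\ell^* \overline{T} J_e ) = \int_U \langle h^{-1}\Phi, (h\ell)^{-1}\Phi \rangle_{\mathcal{K}} \, dh = \int_U \langle h\ell h^{-1}\Phi, \Phi \rangle_{\mathcal{K}} \, dh .
\end{equation}

Now take $y = g \in B$ and $\ell = \ell_g$ in \eqref{E:local}. Since $h\ell_g g = s_g^{-1} h g \gamma$, condition (b) gives $\| \Phi(h\ell_g g) - \Phi(hg\gamma) \| \leq \omega(hg\Gamma)$. By condition (a),
\[
\operatorname{Re} \Tr( J_{\ell_g}^* T_{g\Gamma} J_e ) \geq |\varphi(\gamma)|^2 - \int_U \omega(hg\Gamma) \, dh .
\]
The integral of the right side over $g \in B$ is at least $\beta|\varphi(\gamma)|^2 - \varepsilon$. Replacing $T_{g\Gamma}$ by $\overline{T}$ changes the left side by at most $\| T_{g\Gamma} - \overline{T} \|_1$. The proposition now follows from \eqref{E:nearconstant} and \eqref{E:global}.
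\end{proof}

\subsection{Character Rigidity}

\begin{proposition}\label{P:vanish}
We have $\varphi(\gamma) = 0$ for every $\gamma \in \Gamma \setminus \{e\}$.
\end{proposition}
\begin{proof}
Choose $a \in G_1 \setminus \{e\}$ such that $\Ad(a)$ is diagonalizable with positive eigenvalues. For $y \in G_1$, compute $\Ad(a^{-j} y a^j)$ in an eigenbasis. Each matrix entry is a geometric progression in $j$, so the sequence $a^{-j} y a^j$ either stays bounded or tends to infinity as $j \to +\infty$. The elements $y$ for which it stays bounded form a proper parabolic subgroup $P$, defined by the vanishing of certain matrix entries.

For $\ell \neq e$, the set $\{ h \in G_1 : h\ell h^{-1} \in P \}$ is the zero set of finitely many real analytic functions. It is not all of $G_1$, since otherwise $P$ would contain a nontrivial normal subgroup of $G_1$. It is therefore a null set.

Keep the choices made before Proposition \ref{P:class}. Let $\varepsilon > 0$ and let $\Phi$ be $(Q,\varepsilon)$-admissible. By Proposition \ref{P:admissible}, we may apply Proposition \ref{P:class} to $a^j\Phi$ for every $j$. This gives
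\[
\operatorname{Re} \int_B \int_U \langle a^{-j} h\ell_g h^{-1} a^j \Phi, \Phi \rangle_{\mathcal{K}} \, dh \, dg \ \geq\ \beta|\varphi(\gamma)|^2 - \varepsilon - 4|\Omega|\sqrt{2C_0\varepsilon}.
\]
For every $g \in B$ and almost every $h$, the element $a^{-j}h\ell_g h^{-1}a^j$ tends to infinity in $G_1$. By Proposition \ref{P:noinv}, the Howe--Moore property of $G_1$ and dominated convergence, the left side tends to zero. Hence $\beta|\varphi(\gamma)|^2 \leq \varepsilon + 4|\Omega|\sqrt{2C_0\varepsilon}$. As $\beta$, $\Omega$ and $C_0$ do not depend on $\varepsilon$, we conclude that $\varphi(\gamma) = 0$.
\end{proof}

\begin{theorem}\label{T:characters}
Let $G$ be a connected semisimple real Lie group with trivial center, no compact factors and real rank at least two, and let $\Gamma < G$ be an irreducible lattice. Then every character of $\Gamma$ is finite-dimensional or equal to $\delta_e$.
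\end{theorem}
\begin{proof}
For simple $G$ this is Peterson's theorem \cite{Pe14}; see also \cite{BH21}. Otherwise, let $\varphi \neq \delta_e$ be a character. By Theorem \ref{T:charm} and Connes' theorem, its factor is finite-dimensional or is the hyperfinite $\mathrm{II}_1$ factor. In the second case Proposition \ref{P:vanish} would give $\varphi = \delta_e$.
\end{proof}

\begin{thebibliography}{DGGHL25}

\bibitem[BBHP22]{BBHP22} U.~Bader, R.~Boutonnet, C.~Houdayer and J.~Peterson, \emph{Charmenability of arithmetic groups of product type}, Invent. Math. 229 (2022).

\bibitem[BDL16]{BDL16} U.~Bader, B.~Duchesne and J.~L\'ecureux, \emph{Amenable invariant random subgroups}, Israel J. Math. 213 (2016).

\bibitem[BGL24]{BGL24} U.~Bader, T.~Gelander and A.~Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, arXiv:2411.07033.

\bibitem[BS06]{BS06} U.~Bader and Y.~Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. 163 (2006).

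\bibitem[Be07]{Be07} B.~Bekka, \emph{Operator-algebraic superrigidity for $\mathrm{SL}_n(\Z)$, $n \geq 3$}, Invent. Math. 169 (2007).

\bibitem[BH21]{BH21} R.~Boutonnet and C.~Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES 133 (2021).

\bibitem[BM00]{BM00} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).

\bibitem[Ci15]{Ci15} C.~Ciobotaru, \emph{A unified proof of the Howe--Moore property}, J. Lie Theory 25 (2015).

\bibitem[Co76]{Co76} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem[Cr17]{Cr17} D.~Creutz, \emph{Stabilizers of actions of lattices in products of groups}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem[CP17]{CP17} D.~Creutz and J.~Peterson, \emph{Stabilizers of ergodic actions of lattices and commensurators}, Trans. Amer. Math. Soc. 369 (2017).

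\bibitem[DGGHL25]{DGGHL25} A.~Dogon, M.~Glasner, Y.~Gorfine, L.~Hanany and A.~Levit, \emph{Non-uniform higher-rank lattices are character rigid}, arXiv:2507.21862.

\bibitem[HT16]{HT16} Y.~Hartman and O.~Tamuz, \emph{Stabilizer rigidity in irreducible group actions}, Israel J. Math. 216 (2016).

\bibitem[HM79]{HM79} R.~Howe and C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem[KS09]{KS09} D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$}, J. Eur. Math. Soc. 11 (2009); arXiv:0808.2368.

\bibitem[MY26]{MY26} S.~Machado and Y.~Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem[Ma91]{Ma91} G.~Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem[NZ02]{NZ02} A.~Nevo and R.~Zimmer, \emph{A generalization of the intermediate factors theorem}, J. Anal. Math. 86 (2002).

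\bibitem[OS70]{OS70} D.~Ornstein and L.~Sucheston, \emph{An operator theorem on $L_1$ convergence to zero with applications to Markov kernels}, Ann. Math. Statist. 41 (1970).

\bibitem[Pe14]{Pe14} J.~Peterson, \emph{Character rigidity for lattices in higher-rank groups}, preprint, 2014.

\bibitem[PT16]{PT16} J.~Peterson and A.~Thom, \emph{Character rigidity for special linear groups}, J. Reine Angew. Math. 716 (2016).

\bibitem[PS70]{PS70} R.~Powers and E.~St{\o}rmer, \emph{Free states of the canonical anticommutation relations}, Comm. Math. Phys. 16 (1970).

\bibitem[Sh00]{Sh00} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem[SZ94]{SZ94} G.~Stuck and R.~Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Ann. of Math. 139 (1994).

\bibitem[Zi84]{Zi84} R.~Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

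\end{thebibliography}

\end{document}
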